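\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\allowdisplaybreaks

\begin{document}

\title{Properness of weighted $K$-energy and Einstein--Maxwell metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a K\"ahler class contains a metric of constant weighted scalar curvature whenever the weighted $K$-energy is proper, for an arbitrary positive weight. This removes the log-concavity assumption, which excluded the conformally K\"ahler Einstein--Maxwell equation. As applications, we show that the blow-up of any compact toric K\"ahler manifold of dimension at least two at a fixed point carries an Einstein--Maxwell metric, and that every K\"ahler class on a toric manifold contains $\mu$-cscK metrics.
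\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega_0)$ be a compact K\"ahler manifold of dimension $n$ with a Hamiltonian action of a compact torus $T$ by holomorphic isometries. Choose holomorphic vector fields $X_1,\dots,X_r$ whose imaginary parts generate $T$, and real functions $\theta^0_a$ with $i_{X_a}\omega_0=\sqrt{-1}\bar\p\theta_a^0$. Let $\cH$ be the space of $T$-invariant K\"ahler potentials. For $\phi\in\cH$, the metric $\omega_\phi=\omega_0+\ddb\phi$ has the moment map
$$\theta=(\theta_a),\qquad \theta_a=\theta_a^0+X_a(\phi),$$
whose image is a polytope $P$ independent of $\phi$.

In \cite{La}, Lahdili attached to smooth functions $v>0$ and $w$ on $P$ the equation
\begin{equation}\label{main}
S_v(\phi):=S(\omega_\phi)-2\frac{v_a}{v}(\theta)\,\Delta_\phi\theta_a-\frac{v_{ab}}{v}(\theta)\langle\p\theta_a,\p\theta_b\rangle=w(\theta).
\end{equation}
Here $S$ and $\Delta_\phi$ are the traces of $\Ric$ and $\ddb$, subscripts on $v$ are derivatives, and repeated indices are summed. (Lahdili's second weight is our $2vw$.) The solutions are the critical points of a weighted $K$-energy $\cM$. Two cases concern us. In both, $\ell$ is an affine function on $P$ and $c$ is a constant.

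If $v=e^\ell$ and $w=\lambda\ell+c$, the solutions are the \emph{$\mu^\lambda$-cscK metrics} of Inoue \cite{I1}. They include K\"ahler--Ricci solitons, and they give the critical points of Perelman's $W$-functional within a K\"ahler class \cite{I2}.

If $n\ge2$, $\ell>0$, $v=\ell^{1-2n}$ and $w=c\ell^{-2}$, then \eqref{main} says that the Hermitian metric $\ell(\theta)^{-2}g_\phi$ has constant scalar curvature $2c$. It is then called a \emph{conformally K\"ahler Einstein--Maxwell metric} \cite{AM}. For $n=2$ it solves the Einstein--Maxwell equations \cite{Le1}.

Apostolov, Jubert and Lahdili \cite{AJL} proved that the existence of a weighted extremal metric implies the properness of $\cM$ modulo $T^{\mathbb C}$, when $T$ is maximal. The converse is expected for all weights. For $v=1$ it is the theorem of Chen and Cheng \cite{CC}. Di Nezza, Jubert and Lahdili \cite{DJL} and Han and Liu \cite{HL} extended it to all $v$ such that $\log v$ is concave; see also \cite{BJT}, and \cite{BJ} for the relation with $K$-stability. The Einstein--Maxwell weight is log-convex. To our knowledge the converse has remained open without log-concavity, apart from special settings such as toric manifolds and the weights of Sasaki geometry (cf. \cite{LLS,AC}). We prove it in general.

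\begin{theorem}\label{A}
Let $v>0$ and $w$ be any smooth functions on $P$. If $\cM$ is proper modulo $T^{\mathbb C}$, then \eqref{main} has a smooth solution $\phi\in\cH$.
\end{theorem}

In particular, for maximal $T$, a $T$-invariant solution of the Einstein--Maxwell case of \eqref{main} exists if and only if the corresponding $K$-energy is proper.

To produce solutions we use the idea of Wang, Zhou and Zhu \cite{WZZ}, which builds on \cite{D,ZZ}. On a toric Fano manifold they computed the modified Futaki invariant of toric degenerations as a linear functional on convex functions. Once the weight is chosen so that this functional vanishes on affine functions, a radial integration by parts shows that it is positive, and the modified $K$-energy is proper. This gave a new proof of the existence of toric K\"ahler--Ricci solitons \cite{WZ}. Their argument needs the polytope to be anticanonical. Our observation is that, if the weight is concentrated near one corner of the polytope, only that corner has to be of a special shape.

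\begin{theorem}\label{B}
Let $(M,\omega_0)$ be a compact toric K\"ahler manifold of dimension $n\ge2$. Let $\pi:\widetilde M\to M$ be the blow-up of a fixed point, with exceptional divisor $E$. For all small $\varepsilon>0$, the class $\pi^*[\omega_0]-2\pi\varepsilon[E]$ contains a K\"ahler metric which is conformal to a non-K\"ahler Einstein--Maxwell metric.
\end{theorem}

The gluing theorem for weighted extremal metrics \cite{Hal} starts from a solution on $M$. Theorem \ref{B} assumes nothing about $M$, which may be one of the unstable examples of \cite{D}. It implies that every smooth compact toric surface carries an Einstein--Maxwell metric (Corollary \ref{surf}). For earlier examples see \cite{Le2,AM,FO}.

With an exponential weight no blow-up is needed, and the Wang--Zhu theorem has an analogue in every K\"ahler class.

\begin{theorem}\label{C}
Let $(M,\omega_0)$ be a compact toric K\"ahler manifold. For all large $\lambda$ and each fixed point $q$, the class $[\omega_0]$ contains a $\mu^\lambda$-cscK metric for which $\ell(\theta)$ attains its maximum only at $q$.
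\end{theorem}

Existence in every class was known on certain ruled manifolds \cite{Gu,I1}.

The proof of Theorem \ref{A} follows the plan of \cite{CC}, and we give all the estimates. The new step is Lemma \ref{Lp}, where $|\theta|^2$ serves as a barrier for the term which log-concavity allowed one to discard. Theorem \ref{A} is proved in Sections 2--4, Theorem \ref{C} in Section 5, and Theorem \ref{B} in Section 6.

\section{Weighted scalar curvature and weighted $K$-energy}

All functions and forms below are $T$-invariant. We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product of $\omega_\phi$, and add a subscript $0$ when $\omega_0$ is used. Thus $X_a(f)=\langle\p\theta_a,\p f\rangle$. Put $V=\log v$ and
$$dm=v(\theta)\frac{\omega_\phi^n}{n!}=e^F\frac{\omega_0^n}{n!},\qquad \Delta_vf=\Delta_\phi f+V_a(\theta)X_a(f).$$
Then $\int f_1\Delta_vf_2\,dm=-\int\langle\p f_1,\p f_2\rangle\,dm$. A variation $\psi$ of $\phi$ changes $dm$ by $\Delta_v\psi\,dm$.

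Let $\chi$ be a closed real $(1,1)$-form with $i_{X_a}\chi=\sqrt{-1}\bar\p\theta^\chi_a$. We set
$$\tr_v\chi=\tr_\phi\chi+V_a(\theta)\theta_a^\chi .$$
For $\omega_0$, $\ddb f$ and $\Ric(\omega_0)$ we take $\theta^\chi_a=\theta_a^0$, $X_a(f)$ and $-\Delta_0\theta_a^0$, respectively.

\begin{lemma}\label{identities}
We have
\begin{equation}\label{id}
\Delta_v\theta_a=X_a(F)+\Delta_0\theta_a^0,\qquad S_v=\tr_v\Ric(\omega_0)-\Delta_vF.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is obtained by applying $L_{X_a}$ to the two expressions of $dm$ (cf. \cite[Section 2]{WZZ}). The definition of $F$ also gives
$$\Delta_\phi F=\Delta_\phi V(\theta)+\tr_\phi\Ric(\omega_0)-S(\omega_\phi).$$
Add $V_aX_a(F)=V_a(\Delta_v\theta_a-\Delta_0\theta_a^0)$, and use $v_{ab}/v=V_{ab}+V_aV_b$.
\end{proof}

Let $\cD\psi=\nabla^{2,0}\psi$, and take adjoints with respect to $dm$. Define a self-adjoint operator $\mathcal P_\chi$ by
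$$\int\psi'\,\mathcal P_\chi\psi\,dm=\operatorname{Re}\int\chi_{i\bar j}\psi_{\bar i}\psi'_j\,dm,$$
where indices refer to a unitary frame of $\omega_\phi$.

\begin{lemma}\label{variation}
Let $G$ be $S_v$, $\tr_v\chi$, or a function of $\theta$. Under a variation $\psi$ of $\phi$,
$$\delta G=\langle\p G,\p\psi\rangle+\mathcal P\psi,$$
where $\mathcal P=-\cD^*\cD$, $\mathcal P_\chi$, or $0$, respectively.
\end{lemma}

\begin{proof}
The first case is Lahdili's variation formula \cite[Appendix B]{La}. The third follows from $\delta\theta_a=X_a(\psi)$. In the second,
$$\delta\tr_v\chi=-\chi_{i\bar j}\psi_{j\bar i}+V_{ab}\theta_a^\chi X_b(\psi).$$
Since $d\chi=0$, integration by parts gives
$$\mathcal P_\chi\psi=-\chi_{i\bar j}\psi_{j\bar i}-\langle\p\tr_\phi\chi,\p\psi\rangle-V_a\langle\p\theta^\chi_a,\p\psi\rangle .$$
The difference of these two expressions is $\langle\p\tr_v\chi,\p\psi\rangle$.
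\end{proof}

Since $\mathcal P$ is self-adjoint, the one-form $\psi\mapsto\int\psi G\,dm$ on $\cH$ is closed. Along a path, the second derivative of its primitive is
\begin{equation}\label{second}
\int(\ddot\phi-|\p\dot\phi|^2)G\,dm+\int\dot\phi\,\mathcal P\dot\phi\,dm .
\end{equation}
The \emph{weighted $K$-energy} is defined by $\cM(0)=0$ and
$$d\cM(\psi)=-\int\psi\,(S_v-w(\theta))\,dm .$$
We also use Aubin's functionals $I(\phi)=\frac1{n!}\int\phi(\omega_0^n-\omega_\phi^n)$ and $J(\phi)=\int_0^1I(s\phi)\frac{ds}s$. They satisfy $\frac1{n+1}I\le J\le\frac n{n+1}I$.

\begin{definition}
For $\sigma\in T^{\mathbb C}$ let $\phi_\sigma$ be a potential of $\sigma^*\omega_\phi$. We say that $\cM$ is proper modulo $T^{\mathbb C}$ if there are $\delta,C>0$ such that
$$\cM(\phi)\ge\delta\inf_{\sigma\in T^{\mathbb C}}I(\phi_\sigma)-C,\qquad\forall\,\phi\in\cH .$$
\end{definition}

Along the flow of $\operatorname{Re}(c_aX_a)$, $c_a\in\mathbb R$, the potentials can be chosen with $\dot\phi=c_a\theta_a$. Then $\ddot\phi=|\p\dot\phi|^2$ and $\cD\dot\phi=0$. By \eqref{second}, $\cM$ is affine along these paths, and also along $\phi+s$. So if $\cM$ is bounded below, then at every $\phi$
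\begin{equation}\label{fut}
d\cM(1)=0,\qquad d\cM(\theta_a)=0 .
\end{equation}

\begin{lemma}\label{entropy}
If $\sup\phi=0$, then $\int F\,dm\le\cM(\phi)+CI(\phi)+C$.
\end{lemma}

\begin{proof}
The variation of $\int F\,dm$ is $\int\psi\Delta_vF\,dm$. By \eqref{id}, the functional $\int F\,dm-\cM$ has variation $\int\psi(\tr_v\Ric(\omega_0)-w)\,dm$. Integrating along $s\phi$, we bound it by
$$C+C\sum_j\int(-\phi)\,\omega_0^j\wedge\omega_\phi^{n-j}\le C+C\int(-\phi)\,\omega_\phi^n\le C+CI(\phi).\qedhere$$
\end{proof}

\section{A priori estimates for general weights}

In this section we prove

\begin{theorem}\label{apriori}
Let $\eta$ be a smooth real $(1,1)$-form and $H$ a smooth function on $M\times P$. Suppose that $\phi\in\cH$ satisfies $\sup\phi=0$, $\int F\,dm\le E_0$ and
\begin{equation}\label{system}
\Delta_vF=\tr_\phi\eta+H(\cdot,\theta).
\end{equation}
Then $\omega_\phi\ge C^{-1}\omega_0$ and $\|\phi\|_{C^k}\le C_k$ for all $k$. The constants depend only on $E_0$, the background data, and bounds for $\eta$, $H$ and their derivatives.
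\end{theorem}

Put $\Lambda=\tr_\phi\omega_0$ and $\tau=\tr_0\omega_\phi$. Since $P$ is fixed, $X_a(f)$ is uniformly bounded for all $f\in\cH$. Hence
$$\Delta_vf=\tr_\phi\omega_f-\Lambda+O(1),\qquad f\in\cH .$$
Moreover $|\Delta_vF|\le C(\Lambda+1)$. So we can fix $\kappa\ge2$ such that, with $Z=F+\kappa\phi$,
\begin{equation}\label{kappa}
\Delta_v(F-\kappa\phi)\ge\Lambda-C,\qquad\Delta_vZ\le-\Lambda+C .
\end{equation}

\subsection{The $C^0$-estimate}

We use Yau's theorem \cite{Y} and two standard estimates for potentials $f$ with $\sup f=0$. First, $\int e^{-2\alpha f}\omega_0^n\le C$ for some fixed $\alpha\in(0,1]$ \cite{T}. Second, a bound for $\omega_f^n/\omega_0^n$ in $L^p$, $p>1$, gives a bound for $\|f\|_{C^0}$ \cite{K}. The auxiliary potential $\psi$ below comes from \cite{CC}. The idea of comparing it directly with $\phi$ is due to Deruelle and Di Nezza \cite{DD}.

\begin{lemma}\label{C0}
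$|\phi|+|F|\le C$.
\end{lemma}

\begin{proof}
Let $\psi,\rho\in\cH$ have supremum zero and solve
$$\omega_\psi^n=b_1^{-1}\sqrt{1+F^2}\,e^F\omega_0^n,\qquad\omega_\rho^n=b_2^{-1}e^{-\alpha\phi}\omega_0^n .$$
The normalizing constants $b_1,b_2$ are bounded above and away from zero; for $b_1$ we use $E_0$. The second density is bounded in $L^2$, so $|\rho|\le C$.

Let $\delta=\alpha/\kappa\le\frac12$. At a minimum point of $\phi-\delta\psi-\delta\rho$ we have $\omega_\phi\ge\delta\omega_\psi+\delta\omega_\rho$. There, $\omega_\phi^n\ge\delta^n\omega_\psi^n$ gives $|F|\le C$, and then $\omega_\phi^n\ge\delta^n\omega_\rho^n$ gives $\phi\ge-C$. As $\psi,\rho\le0$, the minimum is at least $-C$. Therefore
\begin{equation}\label{compare}
\alpha\psi-\kappa\phi\le C\quad\text{on }M .
\end{equation}
By \eqref{kappa} and the arithmetic--geometric mean inequality,
$$\Delta_v(F+\alpha\psi-\kappa\phi)\ge\alpha\tr_\phi\omega_\psi-C\ge C^{-1}(1+F^2)^{\frac1{2n}}-C .$$
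So $F\le C$ at a maximum point of $F+\alpha\psi-\kappa\phi$, and this maximum is bounded above by \eqref{compare}. Thus $F\le C-\alpha\psi$ on $M$. It follows that $e^F$ is bounded in $L^2$ and $\sqrt{1+F^2}e^F$ in $L^{3/2}$. Hence $\phi$ and $\psi$ are bounded, and $F\le C$.

At a minimum point of $Z$, \eqref{kappa} gives $\Lambda\le C$. Since $\Lambda\ge C^{-1}e^{-F/n}$, we get $F\ge-C$.
\end{proof}

Now $\omega_\phi^n$, $dm$ and $\omega_0^n$ are uniformly comparable. Put $N=\sum_a|\p\theta_a|^2=\sum_a|X_a|^2$. Then
\begin{equation}\label{elem}
\tau\ge C^{-1},\quad C^{-1}\tau^{1/n}\le\Lambda\le C\tau^n,\quad N\le C\tau,\quad|\p f|_0^2\le\tau|\p f|^2 .
\end{equation}

\subsection{The integral estimate}

\begin{lemma}\label{AY}
$\Delta_v\log\tau\ge\tau^{-1}\Delta_0F-CN-C\Lambda$.
\end{lemma}

\begin{proof}
The Aubin--Yau inequality gives
$$\Delta_\phi\log\tau\ge\tau^{-1}\Delta_0\big(F-V(\theta)\big)-C\Lambda .$$
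Since $\ddb\theta_a=L_{X_a}\omega_\phi$, we have $\Delta_0\theta_a=X_a(\tau)+O(\tau)$. So by \eqref{elem},
$$\Delta_0V(\theta)=V_a\Delta_0\theta_a+V_{ab}\langle\p\theta_a,\p\theta_b\rangle_0\le V_aX_a(\tau)+C\tau+C\tau N .$$
The term $V_aX_a(\tau)$ is cancelled by the first order part of $\Delta_v\log\tau$.
\end{proof}

If $V$ is concave, the term $-CN$ can be omitted. In general we absorb it by means of \eqref{id}.

\begin{lemma}\label{Lp}
$\int\tau^p\,dm\le C_p$ for every $p\ge1$.
\end{lemma}

\begin{proof}
By \eqref{id}, $\Delta_v\theta_a=X_a(Z)+O(1)$. Also $|X_a(Z)|\le\sqrt N|\p Z|$. Thus
$$\Delta_v|\theta|^2=2N+2\theta_a\Delta_v\theta_a\ge N-C|\p Z|^2-C .$$
Furthermore, $\Delta_v\phi^2\ge2|\p\phi|^2-C\Lambda$ and $\tau^{-1}\Delta_0F\ge\tau^{-1}\Delta_0Z-\kappa$. By Lemma \ref{AY} there are uniform constants $K,C_1$ such that $U=\log\tau+K|\theta|^2+\phi^2$ satisfies
$$\Delta_vU\ge\tau^{-1}\Delta_0Z+N+|\p\phi|^2-C_1(|\p Z|^2+\Lambda).$$
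Let $\gamma(z)=B(z-\sup Z-1)^2$, where $B>0$ will depend on $p$. On the range of $Z$ we have $\gamma'\le-2B$. Set $W=U+\gamma(Z)$. By \eqref{kappa},
\begin{equation}\label{W}
\Delta_vW\ge\tau^{-1}\Delta_0Z+N+|\p\phi|^2+(2B-C_1)(|\p Z|^2+\Lambda)-CB .
\end{equation}

We integrate \eqref{W} against $e^{pW}dm$. The left side gives $-p\int e^{pW}|\p W|^2dm$. For the first term on the right, write $\tau^{-1}e^{pW}dm=e^Y\omega_0^n/n!$ with
$$Y=(p-1)W+K|\theta|^2+\phi^2+\gamma(Z)+Z-\kappa\phi ,$$
and integrate by parts with respect to $\omega_0$. The contribution of $\gamma(Z)$ is nonnegative, because $\gamma'<0$. By \eqref{elem},
\begin{align*}
\int e^{pW}\tau^{-1}\Delta_0Z\,dm
&=-\int e^{pW}\tau^{-1}\langle\p Y,\p Z\rangle_0\,dm\\
&\ge-\int e^{pW}\big(p|\p W|+C\sqrt N+C|\p\phi|+|\p Z|\big)|\p Z|\,dm\\
&\ge-\int e^{pW}\big(p|\p W|^2+N+|\p\phi|^2+(p+C_2)|\p Z|^2\big)dm ,
\end{align*}
where $C_2$ is independent of $B$ and $p$. Choosing $2B=C_1+C_2+p$, we obtain
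$$\int e^{pW}\Lambda\,dm\le C_p\int e^{pW}dm .$$
Since $|W-\log\tau|\le C_p$, this gives $\int\tau^{p+1/n}dm\le C_p\int\tau^pdm$. As $\int\tau\,\omega_0^n$ is fixed, the lemma follows by induction.
\end{proof}

\subsection{Higher order estimates}

The next two lemmas adapt arguments of \cite{CC,CH}.

\begin{lemma}\label{Moser}
Let $k$ be fixed, and let $h\ge C^{-1}$ be a smooth function such that
$$\int h^{p-2}|\p h|^2dm\le C\int\tau^kh^p\,dm,\qquad\forall\,p\ge2 .$$
Then $\sup h\le C\int h\,dm$.
\end{lemma}

\begin{proof}
Choose $q<2$ whose Sobolev exponent $q^*$ is larger than $2$, and choose $1<s<q^*/2$. By \eqref{elem}, H\"older's inequality and Lemma \ref{Lp},
$$\big\||\p h^{p/2}|_0\big\|_{L^q}^2\le C\int|\p h^{p/2}|^2dm\le Cp^2\|h^p\|_{L^s}.$$
The Sobolev inequality of $\omega_0$ gives $\|h^p\|_{L^{q^*/2}}\le Cp^2\|h^p\|_{L^s}$. Moser iteration yields $\sup h\le C\|h\|_{L^{2s}}$, and interpolation finishes the proof.
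\end{proof}

\begin{lemma}\label{C2}
$|\p F|+\tau\le C$.
\end{lemma}

\begin{proof}
Let $Q=|\p F|^2$ and $G=V(\theta)$. The Bochner formula for $\Delta_v$ is
$$\Delta_vQ=|F_{ij}|^2+|F_{i\bar j}|^2+2\langle\p\Delta_vF,\p F\rangle+(R_{i\bar j}-G_{i\bar j})F_{\bar i}F_j-\operatorname{Re}(G_{ij}F_{\bar i}F_{\bar j}).$$
Here $R_{i\bar j}-G_{i\bar j}=\Ric(\omega_0)_{i\bar j}-F_{i\bar j}$. Since $\cD\theta_a=0$, we have $|G_{ij}|\le CN$. Note also that
$$\langle\p Q,\p F\rangle=\operatorname{Re}(F_{ij}F_{\bar i}F_{\bar j})+F_{i\bar j}F_{\bar i}F_j,\qquad|\Delta_vF|\le C\tau^n .$$
So $h=1+e^{F/2}Q$ satisfies
\begin{align*}
e^{-F/2}\Delta_vh&=\Delta_vQ+\langle\p Q,\p F\rangle+\tfrac14Q^2+\tfrac12Q\Delta_vF\\
&\ge|F_{ij}+\tfrac12F_iF_j|^2+2\langle\p\Delta_vF,\p F\rangle-C\tau^nQ .
\end{align*}
Multiply by $e^{F/2}h^{p-1}$ and integrate by parts, moving the derivative off $\Delta_vF$. We get
\begin{align*}
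(p-1)\int h^{p-2}|\p h|^2dm\le{}&2\int e^{F/2}h^{p-1}\Delta_vF\,(\Delta_vF+\tfrac12Q)\,dm+C\int\tau^nh^pdm\\
&+2(p-1)\int e^{F/2}h^{p-2}\Delta_vF\,\langle\p h,\p F\rangle\,dm .
\end{align*}
By the Cauchy--Schwarz inequality, Lemma \ref{Moser} applies with $k=2n$. Since $\int Q\,dm=-\int F\Delta_vF\,dm\le C$, we conclude that $Q\le C$.

Next, Lemma \ref{AY} gives $\Delta_v\log\tau\ge\tau^{-1}\Delta_0F-C\tau^n$. Integrate this against $\tau^pdm$. Using \eqref{elem} and $Q\le C$, we find
\begin{align*}
p\int\tau^p|\p\log\tau|^2dm&\le\int\tau^{p-1}\big((p-1)\langle\p\log\tau,\p F\rangle_0+|\p F|_0^2\big)dm+C\int\tau^{p+n}dm\\
&\le Cp\int\tau^p|\p\log\tau|\,dm+C\int\tau^{p+n}dm .
\end{align*}
Thus Lemma \ref{Moser} applies to $h=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
By Lemmas \ref{C0} and \ref{C2}, $\omega_\phi$ is uniformly equivalent to $\omega_0$, and $F$ and $\theta$ are uniformly Lipschitz. A solution of a complex Monge--Amp\`ere equation with bounded Laplacian and positive H\"older density has a $C^{2,\beta}$ bound for some $\beta>0$ \cite{W}. We apply this to
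\begin{equation}\label{MA}
\omega_\phi^n=e^{F-V(\theta)}\omega_0^n .
\end{equation}
If $\phi$ is bounded in $C^{k,\beta}$, $k\ge2$, then so is $F$, by the Schauder estimate for \eqref{system}. The density in \eqref{MA} is then bounded in $C^{k-1,\beta}$. Differentiating \eqref{MA}, we bound $\phi$ in $C^{k+1,\beta}$.
\end{proof}

\section{From properness to existence}

We use a version of Chen's continuity path (cf. \cite{CC,Has}). The torus is handled by minimizing along orbits, as in \cite{BM}.

Assume that $\cM$ is proper. By \eqref{fut}, there is a function $h$ with $\Delta_vh=S_v-w(\theta)$ at $\phi=0$. Choose $A>0$ such that $\chi=A\omega_0+\ddb h$ is a K\"ahler form. For $0\le t\le1$, consider
\begin{equation}\label{path}
S_v(\phi)-w(\theta)=t\,\Delta_v(h-A\phi),
\end{equation}
where $\Delta_v$ is taken with respect to $\omega_\phi$. It is solved by $\phi=0$ at $t=1$. Note that
\begin{equation}\label{twist}
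\Delta_v(h-A\phi)=\tr_v\chi-A\big(n+V_a(\theta)\theta_a\big).
\end{equation}
So there is a functional $\cJ$ with $\cJ(0)=0$ and $d\cJ(\psi)=\int\psi\Delta_v(h-A\phi)\,dm$. The solutions of \eqref{path} are the critical points of $\cM+t\cJ$.

\begin{lemma}\label{J}
We have $C^{-1}I-C\le\cJ\le CI+C$. If $\phi$ solves \eqref{path} with $t>0$, then $\cJ(\phi)\le\cJ(\phi_\sigma)$ for all $\sigma\in T^{\mathbb C}$.
\end{lemma}

\begin{proof}
Integration along $s\phi$ gives
$$\cJ(\phi)=\int h\,(dm_\phi-dm_0)+A\int_0^1s\int|\p\phi|^2_{\omega_{s\phi}}dm_{s\phi}\,ds .$$
The first term is bounded. For $v=1$ the double integral equals $I-J$, so in general it is comparable with $I$.

If $\phi$ solves \eqref{path}, then $t\,d\cJ(\theta_a)=-d\cM(\theta_a)=0$ by \eqref{fut}. By \eqref{second} and $\chi>0$, $\cJ$ is convex along the flow of each $\operatorname{Re}(c_aX_a)$. Hence $\phi$ minimizes $\cJ$ on its orbit.
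\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The difference of the two sides of \eqref{path} has $dm$-mean zero. By Lemma \ref{variation} and \eqref{twist}, its linearization at a solution is $-\cD^*\cD-t\mathcal P_\chi$. This operator is elliptic and self-adjoint, and for $t>0$ its kernel consists of constants. By the implicit function theorem, every solution with $t>0$ lies on a locally unique smooth family of solutions modulo constants.

Let $\phi_t$, $t\in(t_0,1]$, be the maximal such family with $\phi_1=0$ and $t_0\ge0$. Since $\phi_t$ is a critical point,
$$\frac d{dt}\big(\cM(\phi_t)+t\cJ(\phi_t)\big)=\cJ(\phi_t)\ge-C .$$
Thus $\cM(\phi_t)+t\cJ(\phi_t)\le C$, and so $\cM(\phi_t)\le C$. By Lemma \ref{J} and properness,
$$I(\phi_t)\le C\inf_\sigma\cJ((\phi_t)_\sigma)+C\le C\inf_\sigma I((\phi_t)_\sigma)+C\le C .$$
Normalize $\sup\phi_t=0$. By Lemma \ref{entropy}, $\int F\,dm\le C$. By \eqref{id} and \eqref{twist}, equation \eqref{path} has the form \eqref{system}, with $\eta=\Ric(\omega_0)-t\chi$ and with $H$ uniformly smooth. Theorem \ref{apriori} now gives a smooth solution at $t_0$ as a subsequential limit. If $t_0>0$, the family extends beyond $t_0$, a contradiction. So $t_0=0$, and the limit solves \eqref{main}.
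\end{proof}

\section{Weighted $K$-energy on a toric manifold}

\subsection{The reduction and properness}

Let $M$ be toric, with Delzant polytope $P=\{l_i\ge0\}\subset\mathbb R^n$, where the $dl_i$ are primitive integral vectors. On the facet $l_i=0$ let $d\sigma$ be the measure with $d\sigma\wedge dl_i=\pm dx$. We recall some facts from \cite{Ab,D}.

On the open orbit, $\omega_\phi=\ddb\Phi$ with $\Phi$ a convex function of $\log|z_j|^2$. The Legendre transform $u$ of $\Phi$ is a convex function on $P$, and $u-\sum l_i\log l_i\in C^\infty(P)$. Let $\mathcal C$ be the set of these symplectic potentials, and let $u_0$ correspond to $\phi=0$. Along a path we have $\dot u=-\dot\phi$. Changing $\phi$ by $T^{\mathbb C}$ and by constants amounts to adding affine functions to $u$. Abreu's formula gives $vS_v=-(vu^{ij})_{ij}$. Donaldson's integration by parts gives
\begin{equation}\label{ibp}
\int_Pu^{ij}f_{ij}\,v\,dx=\int_{\p P}fv\,d\sigma-\int_PfS_v\,v\,dx,\qquad f\in C^\infty(P).
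\end{equation}
Define
$$\cL(u)=\int_{\p P}uv\,d\sigma-\int_Puwv\,dx .$$
For a soliton weight, $\cL$ is the functional of \cite{WZZ} which computes the modified Futaki invariant. Comparing first variations by \eqref{ibp}, we get
\begin{equation}\label{red}
(2\pi)^{-n}\cM(\phi)=-\int_P\log\det(u_{ij})\,v\,dx+\cL(u)+{\rm const}.
\end{equation}
Fix an interior point $p$ of $P$. A convex function $u$ is \emph{normalized} if $u\ge u(p)=0$. The proof of the next proposition is that of \cite{D,ZZ,WZZ}; see also \cite{Ju}.

\begin{proposition}\label{toric}
Suppose that $\cL$ vanishes on affine functions, and that for some $\delta>0$
$$\cL(u)\ge\delta\int_{\p P}uv\,d\sigma\quad\text{for all normalized }u\in\mathcal C .$$
Then $\cM$ is proper modulo $T^{\mathbb C}$. Hence \eqref{main} has a solution.
\end{proposition}

\begin{proof}
By \eqref{red}, $\cM$ is unchanged by adding affine functions to $u$, so we may assume that $u$ is normalized. Then $u$ increases along rays from $p$, and $\int_Pu\,dx\le C\int_{\p P}uv\,d\sigma$. By \eqref{ibp}, applied to the potential $u_0$ and to $f=u-u_0$,
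$$\int_Pu_0^{ij}u_{ij}\,v\,dx\le C\int_{\p P}uv\,d\sigma+C .$$
For $r>0$, concavity gives $\log\det(ru_{ij})\le\log\det((u_0)_{ij})+ru_0^{ij}u_{ij}-n$. Taking $r$ small, we get
$$(2\pi)^{-n}\cM(\phi)\ge(\delta-Cr)\int_{\p P}uv\,d\sigma-C_r\ge\delta'\int_Pu\,dx-C .$$
Since $u\ge0$ and $u_0$ is bounded, the Legendre transform gives $\phi\le C$. Therefore
$$J(\phi)=\int\phi\,\frac{\omega_0^n}{n!}+(2\pi)^n\int_P(u-u_0)\,dx\le C+(2\pi)^n\int_Pu\,dx .$$
This proves properness. The last assertion is Theorem \ref{A}.
\end{proof}

\subsection{Exponential weights}

Choose coordinates in which the vertex corresponding to the given fixed point is the origin, and $P$ agrees near it with the orthant $\mathbb R^n_{\ge0}$.

\begin{proof}[Proof of Theorem \ref{C}]
Multiplying the metric by $\lambda$ divides $S_v$ by $\lambda$. So it suffices to solve \eqref{main} on the polytope $\lambda P$ with
$$v=e^{-a\cdot x},\qquad w=c-a\cdot x,\qquad a_i>0 .$$
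If $\lambda P$ is replaced by the orthant, then
$$\Big(\prod_ia_i\Big)\cL(1)=\sum_ia_i+n-c,\qquad\Big(\prod_ia_i\Big)a_j\cL(x_j)=\sum_{i\ne j}a_i+n+1-c .$$
These have a nondegenerate common zero at $a=(1,\dots,1)$, $c=2n$. Near this point, the values of $\cL(1)$ and $\cL(x_j)$ on $\lambda P$ converge to those on the orthant in $C^1$ as $\lambda\to\infty$. Hence there are $(a,c)$, tending to this point, for which $\cL$ vanishes on affine functions on $\lambda P$.

Let $p=(1,\dots,1)$ and $t=a\cdot(x-p)$. Then $w=c'-t$, and $|c'-n|\le\frac14$ for large $\lambda$. We cut off the radial vector field used in \cite{WZZ}. Put $R=2n+4$ and
$$\zeta(t)=0\ \ (t\le R),\qquad\zeta(t)=\min\Big\{1,\frac{e^{(t-R)/2}-1}{2R}\Big\}\ \ (t\ge R).$$
Then $\zeta=1$ for $t\ge2R$. Where $0<\zeta<1$, we have $\zeta'=\frac\zeta2+\frac1{4R}$. So almost everywhere
\begin{equation}\label{cut}
t\zeta'\le(t-n-1)\zeta+\tfrac12 .
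\end{equation}
For large $\lambda$, the field $(1-\zeta(t))(x-p)$ vanishes on all facets of $\lambda P$ other than the coordinate facets. On those its outward normal component is at most $1$. A normalized $u\in\mathcal C$ satisfies $(x-p)\cdot\nabla u\ge u\ge0$. The divergence theorem and \eqref{cut} give
\begin{align*}
\cL(u)&\ge\int_{\lambda P}\Big[(1-\zeta)(x-p)\cdot\nabla u+\big((1-\zeta)(n-t)-t\zeta'-c'+t\big)u\Big]v\,dx\\
&\ge\int_{\lambda P}\big[n+1-c'+(t-n-1)\zeta-t\zeta'\big]uv\,dx\ \ge\ \frac14\int_{\lambda P}uv\,dx .
\end{align*}
Also $\cL(u)\ge\int_{\p(\lambda P)}uv\,d\sigma-C\int_{\lambda P}uv\,dx$. Thus $(1+4C)\cL(u)\ge\int_{\p(\lambda P)}uv\,d\sigma$, and Proposition \ref{toric} applies. The function $-a\cdot x$ attains its maximum only at the origin.
\end{proof}

\section{Einstein--Maxwell metrics on toric blow-ups}

Let $n\ge2$, keep the coordinates of Section 5.2, and put $s=x_1+\dots+x_n$. After multiplication by $\lambda=1/\varepsilon$, the class in Theorem \ref{B} has the polytope
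$$P_\lambda=\lambda P\cap\{s\ge1\}.$$
We also put $P_\infty=\mathbb R^n_{\ge0}\cap\{s\ge1\}$. For affine functions $\ell$ close to $s$ we have $s/2\le\ell\le2s$ on $P_\infty$. We take $v=\ell^{1-2n}$ and $w=n(n+1)\ell^{-2}$, so that
$$\cL_{\lambda,\ell}(u)=\int_{\p P_\lambda}u\,\ell^{1-2n}d\sigma-n(n+1)\int_{P_\lambda}u\,\ell^{-2n-1}dx .$$

\subsection{The limiting functional}

Write $\cL_\infty=\cL_{\infty,s}$. For $n=2$ it corresponds to the Burns metric, which is conformal to the Fubini--Study metric. We study it by a projective change of variables (cf. \cite{AC}):
$$y=x/s,\qquad z=1/s,\qquad\hat u(y,z)=z\,u(y/z).$$
Then $(y,z)\in\Sigma\times(0,1]$, where $\Sigma$ is the standard $(n-1)$-simplex. The function $\hat u$ is convex, or affine, exactly when $u$ is. Let $\av_\Sigma$ and $\av_{\p\Sigma}$ denote averages for the lattice measures, whose masses satisfy $|\p\Sigma|=n(n-1)|\Sigma|$. We have $dx=z^{-n-1}dz\,dy$, and $d\sigma=z^{-n}dz\,d\sigma_{\p\Sigma}$ on the coordinate facets. With $\beta(z)=z^n-z^{n+1}$, this gives
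\begin{equation}\label{split}
\frac{\cL_\infty(u)}{|\Sigma|}=n(n-1)\int_0^1(\av_{\p\Sigma}\hat u-\av_\Sigma\hat u)\,z^{n-2}dz+\av_\Sigma\Big[\hat u(y,1)+\int_0^1\beta''\hat u\,dz\Big].
\end{equation}
Let $y_0$ be the barycenter of $\Sigma$. For smooth $f$,
\begin{equation}\label{parts}
\av_{\p\Sigma}f-\av_\Sigma f=\frac{\av_\Sigma((y-y_0)\cdot\nabla f)}{n-1},\qquad f(1)+\int_0^1\beta''f\,dz=\int_0^1\beta f''dz .
\end{equation}
In particular, $\cL_\infty(u)=0$ whenever $\hat u$ is affine in $y$ and in $z$ separately.

\begin{lemma}\label{model}
Let $u:P_\infty\to[0,\infty]$ be convex and finite in the interior, with $\int_{\p P_\infty}u\,s^{1-2n}d\sigma<\infty$. Then $\cL_\infty(u)\ge0$, and equality implies that $u$ is affine in the interior.
\end{lemma}

\begin{proof}
Let $f$ be convex on $\Sigma$. Integration along rays from $y_0$ gives $n\av_\Sigma f\le f(y_0)+(n-1)\av_{\p\Sigma}f$. By Jensen's inequality,
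$$(n-1)(\av_{\p\Sigma}f-\av_\Sigma f)\ge\av_\Sigma f-f(y_0)\ge0 .$$
Equality forces $f$ to be affine in the interior. This also shows that all integrals in \eqref{split} converge.

Next let $f$ be convex on $(0,1]$. The expression $f(1)+\int\beta''f$ is unchanged by adding affine functions. So we may assume that $f$ vanishes at $1$ and at $z_*=\frac{n-1}{n+1}$. Both $f$ and $\beta''$ are then nonnegative on $(0,z_*]$ and nonpositive on $[z_*,1]$. Hence the expression is nonnegative, and it vanishes only for affine $f$.

Thus $\cL_\infty(u)\ge0$. In the case of equality, $\hat u$ is affine in $y$ and in $z$ separately. Being convex, it is affine.
\end{proof}

\begin{lemma}\label{balance}
For large $\lambda$ there are affine functions $\ell_\lambda$, tending to $s$, such that $\cL_{\lambda,\ell_\lambda}$ vanishes on affine functions.
\end{lemma}

\begin{proof}
Let $\Psi_\lambda(\ell)$ be the restriction of $\cL_{\lambda,\ell}$ to affine functions. The polytope $P_\lambda$ agrees with $P_\infty$ on $\{s\le C^{-1}\lambda\}$, and its other facets have measure $O(\lambda^{n-1})$. The integrands of $\Psi_\lambda$ and of its derivatives are $O(s^{2-2n})$ on the boundary and $O(s^{-2n})$ inside. So $\Psi_\lambda-\Psi_\infty=O(\lambda^{1-n})$ in $C^1$ near $\ell=s$. Since $\Psi_\infty(s)=0$, it suffices to show that the derivative of $\Psi_\infty$ at $s$ is invertible.

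This derivative is the symmetric form
$$\mathcal B(f_1,f_2)=-(2n-1)\cL_\infty\Big(\frac{f_1f_2}s\Big)+2n(n+1)\int\hat f_1\hat f_2\,z^{n-1}dz\,dy .$$
The function $f_1f_2/s$ corresponds to $\hat f_1\hat f_2$. Split the space of affine functions $\hat f$ into the constants, the multiples of $z-\frac n{n+1}$, and the functions of $y$ with mean zero. These three spaces are $\mathcal B$-orthogonal. By \eqref{split} and \eqref{parts},
$$\frac{\mathcal B(f,f)}{|\Sigma|}=\begin{cases}2(n+1),&\hat f=1,\\[3pt]
-\dfrac{2(n-1)}{(n+1)(n+2)},&\hat f=z-\frac n{n+1},\\[8pt]
-\dfrac{2(n^2-n+1)}{n-1}\av_\Sigma\hat f^2,&\hat f=\hat f(y),\ \av_\Sigma\hat f=0 .\end{cases}$$
Hence $\mathcal B$ is nondegenerate.
\end{proof}

\subsection{Positivity on the compact polytopes}

Fix an interior point $p$ of $P_\infty$. We use a compactness argument as in \cite{WZZ}. Here the polytopes also vary and become unbounded.

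\begin{lemma}\label{stable}
There is $\delta>0$ such that, for large $\lambda$ and every normalized continuous convex function $u$ on $P_\lambda$,
$$\cL_{\lambda,\ell_\lambda}(u)\ge\delta\int_{\p P_\lambda}u\,\ell_\lambda^{1-2n}d\sigma .$$
\end{lemma}

\begin{proof}
Otherwise there are $\lambda_k\to\infty$ and normalized $u_k$ such that, with $P_k=P_{\lambda_k}$ and $\ell_k=\ell_{\lambda_k}$,
\begin{equation}\label{contra}
\int_{\p P_k}u_k\ell_k^{1-2n}d\sigma=1,\qquad\liminf_k\ n(n+1)\int_{P_k}u_k\ell_k^{-2n-1}dx\ge1 .
\end{equation}

We first show that no mass is lost at infinity. Foliate $P_k$ by chords in the direction $e=(1,-1,0,\dots,0)$. On each chord $s$ is constant, the parameter length is at most $s$, and $u_k$ is at most the sum of its values at the two ends. On the facet $l_i=0$, the transverse measure of the chords is $|dl_i(e)|\,d\sigma$, and $dl_i(e)$ does not depend on $k$. Hence for $R\ge1$,
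\begin{equation}\label{tail}
\int_{P_k\cap\{s\ge R\}}u_ks^{-2n-1}dx\le C\int_{\p P_k\cap\{s\ge R\}}u_ks^{-2n}d\sigma\le\frac CR .
\end{equation}
In particular the $u_k$ are locally bounded in $L^1$. After passing to a subsequence, they converge locally uniformly in the interior of $P_\infty$ to a normalized convex function $u_\infty$.

No mass is lost at the boundary either. Indeed, $u_k$ increases along rays from $p$. So for fixed large $R$, small $\epsilon$ and large $k$, the integral of $u_k$ over $\{s\le R,\ \operatorname{dist}(x,\p P_\infty)\le\epsilon\}$ is at most
$$C\epsilon\int_{\p P_\infty\cap\{s\le2R\}}u_k\,d\sigma\le C_R\,\epsilon .$$
Together with \eqref{contra} and \eqref{tail}, this gives
\begin{equation}\label{mass}
n(n+1)\int_{P_\infty}u_\infty s^{-2n-1}dx\ge1 .
\end{equation}

Extend $u_\infty$ to $\p P_\infty$ by its limits along rays from $p$. The extension is convex, and $u_\infty\le\liminf u_k$ on the boundary. By Fatou's lemma, $\int_{\p P_\infty}u_\infty s^{1-2n}d\sigma\le1$. Thus $\cL_\infty(u_\infty)\le0$, and $u_\infty$ is affine by Lemma \ref{model}. As it is normalized at an interior point, it vanishes. This contradicts \eqref{mass}.
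\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemmas \ref{balance} and \ref{stable}, Proposition \ref{toric} applies to $P_\lambda$ for large $\lambda$. So there is a K\"ahler metric $g$ with $S_v=n(n+1)\ell^{-2}$, where $\ell=\ell_\lambda(\theta)$. The scalar curvature of $\ell^{-2}g$ is
$$2\big(\ell^2S+2(2n-1)\ell\Delta\ell-2n(2n-1)|\p\ell|^2\big)=2\ell^2S_v=2n(n+1).$$
Since $\ell$ is not constant, $\ell^{-2}g$ is not K\"ahler for the given complex structure. Finally, replace $g$ by $\varepsilon g$.
\end{proof}

\begin{corollary}\label{surf}
Every smooth compact toric surface carries a conformally K\"ahler solution of the Einstein--Maxwell equations.
\end{corollary}

\begin{proof}
The surfaces $\mathbb{CP}^2$ and $\mathbb{CP}^1\times\mathbb{CP}^1$ are K\"ahler--Einstein. LeBrun constructed solutions on the other Hirzebruch surfaces \cite{Le2}. Every remaining smooth compact toric surface is the blow-up of a smooth toric surface at a fixed point \cite[Section 2.5]{Fu}, so Theorem \ref{B} applies.
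\end{proof}

\end{document}
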